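\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\renewcommand{\thepart}{\Roman{part}}
\numberwithin{section}{part}
\numberwithin{equation}{part}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbf U}
\newcommand{\bA}{\mathbf A}
\newcommand{\bS}{\mathbf S}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sG}{\mathscr G}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\ca}{\check\alpha}
\newcommand{\pH}{{}^pH^0}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sph}{\mathbf{Sph}}
\newcommand{\Rep}{\mathbf{Rep}}
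\newcommand{\FRep}{\mathbf{FRep}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\title[Twisted Satake equivalence over any ring]{Twisted geometric Satake equivalence over any ring via the M\"uger center of the quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reich's twisted Satake equivalence describes spherical perverse sheaves on the factorizable grassmannian of a complex reductive group, twisted by a factorizable gerbe, with coefficients in a field of characteristic zero. We describe the same category over an arbitrary commutative ring, with no condition on the group, the gerbe or the curve.

At one point of the curve it is the \emph{M\"uger center} of the category of representations of Lusztig's quantum group attached to the quadratic form of the gerbe. Over the powers of the curve it is the corresponding category of factorizable representations. Over a field of any characteristic this center consists of the representations of the twisted dual group. Over $\Z$ it need not be the representation category of any flat group scheme.
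\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Our main result, Theorem~\ref{main}, extends the twisted factorizable Satake equivalence of Reich \cite[Theorem IV.8.3]{Re} from fields of characteristic zero to all commutative rings.

Let $G$ be a connected complex reductive group, $X$ a smooth complex curve and $R$ a commutative ring. Let $\sG_n$ be a symmetric factorizable (sf) $R^\times$-gerbe on the grassmannians $\Gr_{G,X^n}$, with quadratic form $Q$, and let $\sG$ be its fiber at a point of $X$. The form $Q$ determines a divided power quantum group over $R$, whose representations form a braided category. Write $\bZ_Q(R)$ for the M\"uger center of this category, that is, the objects having trivial double braiding with every object. We prove
\[
 \Sph(\sG)\cong\bZ_Q(R),\qquad \Sph(\sG_n)\cong\FRep_n(\sZ).
\]
The first equivalence is symmetric monoidal. In the second, $\sZ$ is a form of $\bZ_Q(R)$ over $X$ twisted by the gerbe, and outer convolution is respected.

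Without twisting, Mirkovi\'c and Vilonen \cite{MV} treat noetherian rings of finite global dimension, and the factorizable statement goes back to Gaitsgory \cite{Ga1}. With twisting, the theorem in characteristic zero is due to Finkelberg--Lysenko \cite{FL} and Reich. It was refined in \cite{GL,Zh} and recently applied in \cite{Pa}. The closest work we know with other coefficients is that of Dhillon, Li, Yun and Zhu \cite{DLYZ}; see also \cite{Sa}. At one point of the curve, and for twists of finite order coming from a central extension, they identify the derived spherical category, as a monoidal category, with the untwisted one of another group. They allow mod $\ell$ and integral $\ell$-adic coefficients, and state their main theorem in characteristic different from two. Our theorem concerns abelian categories and does not recover their derived statement. At the abelian level it imposes no restriction on the coefficients or the twist, and it includes the symmetry and the factorization.

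In all of these results the answer is governed by a reductive group. Its roots depend on the orders of the values $Q(\ca)$, and over a ring these orders can drop modulo a prime. We show in Corollary~\ref{nogroup} that no flat group scheme can then serve, already for the metaplectic double cover of $\mathrm{SL}_2$ over $\Z$. The M\"uger center is the natural replacement in view of the conjecture of Lurie and Gaitsgory relating twisted Whittaker sheaves to quantum groups \cite{Ga2}. At complex roots of unity it was computed by Negron \cite{Ne}.

The proof has two main tools. The first is the algebra acting on the fiber functor, constructed as in \cite[\S9]{MV} and \cite[VI.10]{FS}. Over the group ring of the coefficient group of the gerbe it is a permutation module, so identities in it can be tested at complex characters, where Reich's theorem applies. The second is a set of raising operators obtained from intersections of opposite semi-infinite orbits, a twisted version of the construction of Schieder and Finkelberg--Krylov--Mirkovi\'c \cite{FKM}. Lowering operators are not constructed geometrically. We obtain them from the fact that quantum group modules are closed under extensions among modules for the positive part.

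\part{Prelude on quantum groups}

\section{The quantum group of a quadratic form}

Fix $T\subset B\subset G$. We write $\Lambda$ for the coweight lattice, $W$ for the Weyl group, $w_0$ for its longest element, $\alpha_i$ and $\ca_i$ for the simple roots and coroots, and $2\rho$ for the sum of the positive roots. Let $A$ be an abelian group with a homomorphism $A\to R^\times$. Let $Q\colon\Lambda\to A$ be a $W$-invariant quadratic form whose bilinear form $\kappa$ satisfies
\begin{equation}\label{restr}
 \kappa(\ca_i,\lambda)=q_i^{\langle\alpha_i,\lambda\rangle},\qquad q_i=Q(\ca_i).
\end{equation}
Put $A_\lambda=\kappa(\lambda,\Lambda)\subset A$. Choose a bilinear form $b\colon\Lambda\times\Lambda\to A$ with $b(\lambda,\lambda)=Q(\lambda)$, and put $b_{ij}=b(\ca_i,\ca_j)$. We use the $q$-integers $(m)_q=(q^m-1)/(q-1)$ and the corresponding factorials and binomials.

For the moment regard the $b_{ij}$ as indeterminates subject only to $b_{ii}=q_i$ and $b_{ij}b_{ji}=q_i^{\langle\alpha_i,\ca_j\rangle}$. They generate a Laurent polynomial ring. Over its fraction field, take the algebra with orthogonal idempotents $1_\lambda$ ($\lambda\in\Lambda$), generators $E_i1_\lambda$ and $F_i1_\lambda$ of degrees $\pm\ca_i$, and relations
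\begin{gather*}
 (b_{ij}E_iF_j-F_jE_i)1_\lambda=\delta_{ij}\,(\langle\alpha_i,\lambda\rangle)_{q_i}1_\lambda,\\
 \sum_{a+c=N}(-1)^cq_i^{\binom c2}b_{ij}^c\,E_i^{(a)}E_jE_i^{(c)}=0=\sum_{a+c=N}(-1)^cq_i^{\binom c2}b_{ji}^c\,F_i^{(c)}F_jF_i^{(a)} .
\end{gather*}
In the second line $i\ne j$ and $N=1-\langle\alpha_i,\ca_j\rangle$. The divided powers are $E_i^{(n)}=E_i^n/(n)_{q_i}!$ and $F_i^{(n)}=F_i^n/(n)_{q_i}!$. Take the subalgebra that they generate over the Laurent ring and base change it to $R$; call the result $\U$. Define $\U^+$ in the same way using only the $E_i^{(n)}1_\lambda$. Modules will always be direct sums of finitely many weight spaces $M_\lambda=1_\lambda M$. Let $\Rep_Q(R)$ be the category of $\U$-modules.

This is Lusztig's modified algebra, normalized so that no square roots occur. Indeed, adjoin compatible roots $v_i$ of the $q_i$. Put $t_{ij}=b_{ij}v_i^{-\langle\alpha_i,\ca_j\rangle}$ for $i<j$ and $t_{ij}=1$ otherwise, and choose monomials $x_i(\lambda)$ with $x_i(\lambda+\ca_j)=t_{ij}x_i(\lambda)$. Then Lusztig's generators are
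\[
 x_i(\lambda)^{-1}E_i1_\lambda\quad\text{and}\quad v_i^{3-\langle\alpha_i,\lambda\rangle}x_i(\lambda)F_i1_\lambda .
\]
The ring extension is free, so the following standard facts descend.

\begin{enumerate}
\item[(Q1)] \cite[23.1.3]{Lu}. We have $b_{ij}^{ac}E_i^{(a)}F_j^{(c)}=F_j^{(c)}E_i^{(a)}$ for $i\ne j$, and, with $m=\langle\alpha_i,\lambda\rangle$,
\[
 q_i^{ac}E_i^{(a)}F_i^{(c)}1_\lambda=\sum_tq_i^{\binom t2}\binom{m+a-c}{t}_{q_i}F_i^{(c-t)}E_i^{(a-t)}1_\lambda .
\]

\item[(Q2)] \cite[Chapters 14, 21]{Lu}. For dominant $\lambda$ the Weyl module $\Delta(\lambda)$ is $R$-free. It is universal among modules generated by a highest weight vector of weight $\lambda$, and also among those generated by a lowest weight vector $x$ of weight $w_0\lambda$. As a $\U^+$-module it is presented by $E_i^{(a)}x=0$ for $a>-\langle\alpha_i,w_0\lambda\rangle$. The right Weyl module $\Delta'(\lambda)$ is presented over $\U^+$ by a vector $x'$ of weight $\lambda$ with $x'E_i^{(a)}=0$ for $a>\langle\alpha_i,\lambda\rangle$.

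\item[(Q3)] \cite[Chapter 29]{Lu}, \cite{Dot}. Let $\pi$ be a finite set of dominant coweights that is \emph{saturated}, meaning closed downwards. Put $\bS^\pi=\U/(1_\mu:\mu\notin W\pi)$. Every module is an $\bS^\pi$-module for some $\pi$. If $\lambda$ is maximal in $\pi$, the kernel of $\bS^\pi\to\bS^{\pi\setminus\lambda}$ is $\bS^\pi1_\lambda\bS^\pi\cong\Delta(\lambda)\otimes_R\Delta'(\lambda)$.

\item[(Q4)] \cite[\S10]{Li}. Each element $\gamma$ of the crystal $\mathcal B(\lambda)$ has an expression $\gamma=\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_N}^{a_N}\gamma_\lambda$, its string expression, such that the monomials $m_\gamma=F_{i_1}^{(a_1)}\cdots F_{i_N}^{(a_N)}$, applied to the highest weight vector, span $\Delta(\lambda)$. The reversed monomials $m'_\gamma$ in the $E_i^{(a)}$ likewise span $\Delta'(\lambda)$.
\end{enumerate}

The tensor product of modules is given, for $x$ of weight $\lambda$, by
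\begin{equation}\label{coprod}
 E_i^{(n)}(x\otimes y)=\sum_{a+c=n}b(\ca_i,\lambda)^c\,E_i^{(a)}x\otimes E_i^{(c)}y
\end{equation}
and by the analogous formula for $F_i^{(n)}$ with coefficients $q_i^{-ac}b(\lambda,\ca_i)^c$. The braiding is the composite of the quasi-$R$-matrix $\Theta$ with
\begin{equation}\label{diag}
 x\otimes y\mapsto b(\lambda,\mu)\,y\otimes x\qquad(x\in M_\lambda,\ y\in N_\mu).
\end{equation}
Up to units depending on the weights, $\Theta$ is an ordered product, over the positive coroots $\beta$, of the sums
\[
 \sum_n\ \prod_{k=1}^n(Q(\beta)^k-1)\ F_\beta^{(n)}\otimes E_\beta^{(n)} .
\]
Here $E_\beta^{(n)}$ and $F_\beta^{(n)}$ are conjugates under the braid group of $E_i^{(n)}$ and $F_i^{(n)}$, for some $i$ with $q_i=Q(\beta)$. See \cite[Chapter 32]{Lu} and \cite{KR}.

\section{The M\"uger center}

\begin{defn}\label{center}
Let $\bZ_Q(R)\subset\Rep_Q(R)$ be the full subcategory of modules $M$ such that $A_\lambda$ acts trivially on $M_\lambda$ for every $\lambda$, and
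\[
 (q_i-1)E_i=(q_i-1)F_i=0\quad\text{on }M
\]
for every $i$. Let $\bar\bS^\pi$ be the quotient of $\bS^\pi$ by these relations.
\end{defn}

Since $(q_i^n-1)E_i^{(n)}=(q_i-1)E_iE_i^{(n-1)}$, the element $q_i^n-1$ kills $E_i^{(n)}$ in $\bar\bS^\pi$. The same holds for $F_i^{(n)}$.

\begin{lem}
The category $\bZ_Q(R)$ is the M\"uger center of $\Rep_Q(R)$, and its symmetry is \eqref{diag}.
\end{lem}

\begin{proof}
If $M\in\bZ_Q(R)$, then $Q(\beta)^n-1$ kills $E_\beta^{(n)}$ and $F_\beta^{(n)}$ on $M$. So $\Theta=1$ on $M\otimes N$ and on $N\otimes M$, and the double braiding is $\kappa(\lambda,\mu)=1$.

Conversely, suppose $c_{M,N}=c_{N,M}^{-1}$ for all $N$. The off-diagonal terms of the two sides move the weight of $M$ in opposite directions, so they vanish. Thus $\Theta=1$ on both products, and $\kappa(\lambda,\mu)=1$ on $M_\lambda\otimes N_\mu$. Now let $N$ run over the Weyl modules, which are free. The second condition gives the triviality of $A_\lambda$. The terms of $\Theta$ of degree $\ca_i$ give the other relations.
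\end{proof}

\section{Restriction to the positive part}

The next statement is a form of Kempf vanishing; compare \cite{APW}. We prove it because we need it over every ring.

\begin{prop}\label{borel}
Restriction from $\U$-modules to $\U^+$-modules is fully faithful, and its essential image is closed under extensions. In particular, a $\U^+$-action extends to $\U$ in at most one way.
\end{prop}

\begin{proof}
Write $\Hom_+$ and $\Ext_+$ for groups computed in $\U^+$-modules.

First, $\Hom_+(\Delta(\lambda),N)=\Hom_\U(\Delta(\lambda),N)$ for every $\U$-module $N$. Indeed, let $x\in N_{w_0\lambda}$ be killed by $E_i^{(a)}$ for all $a>m=-\langle\alpha_i,w_0\lambda\rangle$. Take $c$ maximal with $y=F_i^{(c)}x\ne0$. Then $y$ is a lowest weight vector for the index $i$, so $F_i^{(m+2c)}E_i^{(m+2c)}y$ is a unit multiple of $y$. If $c>0$, however, (Q1) gives $E_i^{(m+2c)}y=0$. So $c=0$, and (Q2) applies.

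Next, let $I$ be an injective $R$-module and put $\nabla(\mu)=\Hom_R(\Delta'(\mu),I)$. We claim that $\Ext^1_+(\Delta(\lambda),\nabla(\mu))=0$. Let $\pi$ be the saturated set generated by $\lambda$ and $\mu$, and work with $\U^+$-modules having weights in $W\pi$. If $\lambda$ is maximal in $\pi$, the relations in (Q2) hold for reasons of weight. Then $\Delta(\lambda)$ represents $N\mapsto N_{w_0\lambda}$ and is projective. Otherwise $\mu$ is maximal. Then $\nabla(\mu)$ represents $N\mapsto\Hom_R(N_\mu,I)$ and is injective.

Now fix any $\pi$ and put $J=\Hom_R(\bS^\pi,I)$. This is an injective $\bS^\pi$-module, and every $\bS^\pi$-module embeds in one of this form. By (Q3), $J$ is filtered by modules $\nabla(\mu)$, and a free module $P$ is filtered by sums of modules $\Delta(\lambda)$. Hence $\Ext^1_+(P,J)=0$. Also $\Hom_+(P,J)=\Hom_\U(P,J)$, by d\'evissage, since $\Hom_\U(-,J)$ is exact on $\bS^\pi$-modules. Free presentations give $\Hom_+(M,J)=\Hom_\U(M,J)$ for all $\bS^\pi$-modules $M$, and full faithfulness follows.

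Given $0\to K\to P\to M\to0$ with $P$ free, the map $\Hom_+(P,J)\to\Hom_+(K,J)$ is therefore onto, so $\Ext^1_+(M,J)=0$. Finally, embed $N$ in some $J$. Any $\U^+$-extension of $M$ by $N$ is then the kernel of a $\U^+$-linear map $J\oplus M\to J/N$, and this map is $\U$-linear.
\end{proof}

\part{The algebra of the fiber functor}

\section{The fiber functor}

Let $\sG_n$ be an sf $A$-gerbe on the $\Gr_n=\Gr_{G,X^n}$, in the sense of \cite{Re}. We use the following results of that paper; see also \cite{GL}.
\begin{enumerate}
\item[(R1)] The gerbe has a canonical equivariance for the arc group $G(\hat{\mathcal O})_n$, compatible with factorization and convolution. At $t^\lambda$, the torus $T$ acts through the $A$-torsor with monodromy $\kappa(\lambda,\cdot)^{\pm1}$ (Theorem III.2.10 and Proposition III.2.7).
\item[(R2)] Its quadratic form $Q$ is $W$-invariant and satisfies \eqref{restr}. Its class on the standard projective line joining $t^\lambda$ to $t^{\lambda+\ca_i}$ is $q_i^{\pm1}\in H^2(\mathbb P^1,A)=A$ (\S II.7).
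\end{enumerate}

Sheaves are sheaves of $R$-modules in the classical topology. They are weakly constructible, so no finiteness is imposed on stalks. Let $\Sph(\sG_n)$ be the category of equivariant $\sG_n$-twisted perverse sheaves supported on some finite union $Y$ of global Schubert varieties. Define $\Sph(\sG)$ similarly on a fiber $\Gr_G$. Convolution means $\pH$ of the derived convolution.

The stabilizer of $t^\lambda$ is connected and $\pi_1(T)$ surjects onto its fundamental group. By (R1), twisted equivariant local systems on the orbit $\Gr^\lambda$ are therefore the $R$-modules on which $A_\lambda$ acts trivially.

A \emph{disc} is an open subset of $X$ identified with a round disc by a coordinate. A \emph{box} is an open set $V=D_1^{J_1}\times\dots\times D_m^{J_m}\subset X^n$, where the $D_k$ are disjoint discs and the $J_k$ are nonempty and partition $\{1,\dots,n\}$. Boxes form a basis of the topology. Over $V$, the connected components of the torus grassmannian are contractible and are indexed by $\lambda=(\lambda_k)\in\Lambda^m$. Put $|\lambda|=\sum_k\langle2\rho,\lambda_k\rangle$.

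Let $i^\pm_\lambda\colon S^\pm_\lambda\to\Gr_n|_V$ be the corresponding semi-infinite orbits for $B$ and its opposite. They contract onto the component $\lambda$. Choose trivializations $\tau_{\lambda_k}$ of the gerbe at the points $t^{\lambda_k}$ over the centers of the discs. These extend uniquely to $S^\pm_\lambda$. Writing $\pr$ for any projection to $V$, set
\begin{equation}\label{omega}
 \omega_\lambda(\cF)=\pr_!\,(i^+_\lambda)^*\cF\,[\,|\lambda|\,]\cong\pr_*\,(i^-_\lambda)^!\cF\,[\,|\lambda|\,],\qquad\omega=\bigoplus_\lambda\omega_\lambda .
\end{equation}
The isomorphism is Braden's theorem \cite{Br,DG}, whose proof does not depend on the coefficient ring. The twist is harmless, since the gerbe is trivial on a $T$-stable neighborhood of each fixed component, namely a translate of the big cell. Everything in this section and the next also holds after base change to a complex manifold over $V$.

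\begin{prop}\label{exact}
On equivariant complexes, $\omega$ is t-exact and conservative.
\end{prop}

\begin{proof}
When nonempty, $S^\pm_\mu\cap\Gr^\lambda$ has pure dimension $\langle\rho,\lambda\pm\mu\rangle$ \cite[Theorem 3.2]{MV}. Work over each stratum of a suitable stratification of $V$. As in \cite[Theorem 3.5]{MV}, this dimension formula shows that the first expression in \eqref{omega} is right t-exact and the second is left t-exact. If $\cF\ne0$, choose a fiber on which it is nonzero and a maximal orbit $\Gr^\lambda$ in its support there. Then $S^+_{w_0\lambda}$ meets that support only in $t^{w_0\lambda}$, so $\omega(\cF)\neq0$.
\end{proof}

Let $L_i$ be the Levi subgroup with simple root $\alpha_i$. The same pull--push construction through the standard parabolic gives a functor $\Res_i$ to complexes on $\Gr_{L_i}$, and $\omega^{L_i}\circ\Res_i=\omega$ by base change. By Proposition~\ref{exact} for $G$ and $L_i$, the functor $\Res_i$ is t-exact. It commutes with factorization and base change.

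\section{Spherical sheaves as modules}

Call a $\Z[A]$-module a \emph{permutation module} if it is a finite direct sum of modules $\Z[A/A']$ with $A'$ finitely generated. Tensor products of permutation modules are permutation modules. For a character $\chi\colon A\to\C^\times$, write $M_\chi=M\otimes_{\Z[A],\chi}\C$. Call $\chi$ \emph{torsion} if its values are roots of unity.

\begin{lem}\label{detect}
A permutation module $M$ embeds in the product of the $M_\chi$ over all torsion characters.
\end{lem}

\begin{proof}
A nonzero element of $\Z[A/A']$ lies in the group ring of a finitely generated subgroup, and stays nonzero in the group ring of some finite quotient of it. Some character of that quotient detects the element. This character extends to $A/A'$ because $\mathbb Q/\Z$ is divisible.
\end{proof}

\begin{prop}\label{monad}
For each $Y$ there is a sheaf of $R$-algebras $\cA^Y$ on $V$ such that $\omega$ identifies spherical sheaves on $Y|_V$ with perverse sheaves on $V$ carrying an action of $\cA^Y$. The sheaf $\cA^Y$ is locally constant along the diagonal stratification and commutes with base change in $V$ and in $R$. For $R=\Z[A]$, the stalks of each $1_\mu\cA^Y1_\nu$ are permutation modules.
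\end{prop}

Here $1_\nu$ is the projector onto $\omega_\nu$. An action on $\cM$ is a map of sheaves of algebras $\cA^Y\to\mathcal H^0R\mathcal Hom(\cM,\cM)$.

\begin{proof}
The arc group acts on $Y$ through a smooth quotient $K$, of relative dimension $d$, with pro-unipotent kernel. By the second formula in \eqref{omega}, $\omega_\nu$ has a left adjoint with values in equivariant complexes on $Y$, namely
\[
 L_\nu(\cM)=a_!\,\pr^*\cM\,[2d-|\nu|],\qquad a\colon K\times_V(S^-_\nu\cap Y)\to Y .
\]
The first formula gives $\omega_\mu L_\nu(\cM)=\cK_{\mu\nu}\otimes^L\cM$, where
\[
 \cK_{\mu\nu}=\pr_!\,\cL\,[2d+|\mu|-|\nu|].
\]
Here $\cL$ is the rank one local system on $\{(g,y):y\in S^-_\nu\cap Y,\ gy\in S^+_\mu\}$ associated with the $A$-torsor that compares the two trivializations of the gerbe. In a fiber over $V$, the part of this space lying over $\Gr^\lambda$ has dimension
\[
 \langle\rho,\lambda-\nu\rangle+\langle\rho,\lambda+\mu\rangle+d-\langle2\rho,\lambda\rangle=d+\tfrac12(|\mu|-|\nu|).
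\]
So $\cK=\bigoplus\cK_{\mu\nu}$ lies in ordinary degrees $\le0$. Put $\cA^Y=\mathcal H^0(\cK)$.

The stalks of $\cA^Y$ are top cohomology groups with compact support. Each is a direct sum, over the top-dimensional components, of the coinvariants of the monodromy of $\cL$. This gives the permutation property and base change. Local constancy holds because the family is locally trivial over each diagonal stratum.

Both $\omega$ and $L=\bigoplus L_\nu$ commute with base change and with tensoring by complexes on $V$. They do so compatibly with the adjunction, since Braden's isomorphism is composed of base change and adjunction morphisms. Thus $\cK$ is an algebra and $\omega L$ is the monad $\cK\otimes^L-$. By Proposition~\ref{exact} and the Barr--Beck theorem, spherical sheaves are the modules for the monad $\pH(\cK\otimes^L-)$ on perverse sheaves.

For perverse $\cM$, the complex $R\mathcal Hom(\cM,\cM)$ lies in ordinary degrees $\ge0$. Hence maps $\cK\otimes^L\cM\to\cM$ are the same as maps $\cA^Y\to\mathcal H^0R\mathcal Hom(\cM,\cM)$. In the same way, the module axioms say exactly that this is a map of algebras.
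\end{proof}

On one fiber $\Gr_G$, with $Y=\bigcup_{\lambda\in\pi}\Gr^\lambda$, we write $\bA^\pi$ for this algebra. Its modules are the spherical sheaves with weights in $W\pi$. We write $\bA$ for the inverse system of the $\bA^\pi$, and an $\bA$-module means a module over some $\bA^\pi$.

\section{Fusion}\label{fusion}

Let $\bA(V)$ be the inverse system of the algebras $\Gamma(V,\cA^Y)$. The diagonal stratification of a box is conical, so these sections equal the stalk at the center. For a disc $D$, the category $\sZ(D)$ of $\bA(D)$-modules is thus $\Sph(\sG)$ at any point of $D$. For a box, factorization and the K\"unneth formula give $\bA(V)=\bigotimes_k\bA(D_k)$, with the tensor product completed along the inverse systems.

Given disjoint discs $D_1,\dots,D_m\subset D$, restriction from $D^m$ to $\prod D_k$ gives a homomorphism $\bA(D)\to\bigotimes\bA(D_k)$. It depends on identifications of the trivializations $\tau$, but the resulting functor $\prod\sZ(D_k)\to\sZ(D)$ does not. These functors compose transitively and vary locally constantly with the discs, so they make $\sZ(D)$ a braided monoidal category. This is the fusion product. For any inclusion of boxes, the restriction map is a tensor product of such homomorphisms, by base change to a partial diagonal.

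Over $D$, the gerbe on the torus grassmannian is a braided categorical group with invariants $\Lambda$, $A$ and $Q$. These invariants classify it \cite{JS}. We may therefore choose isomorphisms $\tau_{\lambda+\mu}\cong\tau_\lambda\boxtimes\tau_\mu$ over $\{\operatorname{Re}x_1<\operatorname{Re}x_2\}$ which are associative, and for which the half-turn used to define $Q$ acts by $b(\lambda,\mu)$. We fix such a choice.

Then $\omega$ is a braided functor to $\Lambda$-graded modules with the braiding \eqref{diag}. As in \cite{MV,Re}, this commutativity constraint differs from the geometric one by the sign $(-1)^{|\lambda||\mu|}$ coming from the shifts. By $T$-equivariance and (R1), the group $A_\lambda$ acts trivially on $\omega_\lambda$. So the braiding is symmetric, and $\sZ$ is a locally constant stack of symmetric monoidal categories on $X$.

The functors $\Res_i$ give homomorphisms $\bA_{L_i}\to\bA_G$ compatible with the coproducts.

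\section{Raising operators}

Let $R=\Z[A]$; other rings follow by base change. Suppose first that $G$ has semisimple rank one, with simple coroot $\ca$, and put $q=Q(\ca)$. Let $u_-$ be the negative root subgroup. For $n>0$ the map
\[
 \phi\mapsto t^\nu u_-(\phi t^{-n})
\]
identifies $(\C[t]/t^n)^\times$ with $Z_{\nu,n}=S^-_\nu\cap S^+_{\nu+n\ca}$. For $n=0$ this intersection is a point. The two trivializations of the gerbe differ on $Z_{\nu,n}$ by an $A$-torsor. Let $P_{\nu,n}$ be the set of connected components of its total space.

\begin{lem}
The set $P_{\nu,n}$ is a torsor under $A/\langle q^n\rangle$.
\end{lem}

\begin{proof}
For $n>0$, the fundamental group of $Z_{\nu,n}$ is generated by the loop of constants $\phi$. The constants close up to a projective line, with one affine chart in $S^-_\nu$ and the other in $S^+_{\nu+n\ca}$. So the monodromy is the class of the gerbe on this line. The second homology of a component of $\Gr_G$ is $\Z$, and is detected by the determinant bundle of the adjoint representation. The weights of that bundle at the two fixed points show that our line has $n$ times the class of the line for $n=1$. Now apply (R2).
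\end{proof}

If $\cL$ is the associated local system, then $H_c^{2n}(Z_{\nu,n},\cL)=\Z[P_{\nu,n}]$, with $P_{\nu,n}$ the set of point classes. Cup product gives
\[
 H_c^{2n}(Z_{\nu,n},\cL)\otimes H^k_{S^-_\nu}(\cF)\to H^{k+2n}_c(S^+_{\nu+n\ca},\cF).
\]
By \eqref{omega} this defines a map $P_{\nu,n}\to1_{\nu+n\ca}\bA1_\nu$. We write $1_\nu\in P_{\nu,0}$ for the tautological element, which maps to the projector. The construction works in families over boxes, and commutes with base change and factorization.

Over $D^2$, the intersection of opposite orbits has a closed subfamily whose general fiber is $Z_{\nu,n}\times Z_{\nu',n'}$ and whose fiber over the diagonal is $Z_{\nu+\nu',n+n'}$. It is parametrized by
\[
 (z-x_1)^\nu(z-x_2)^{\nu'}u_-\bigl(\phi/(z-x_1)^n(z-x_2)^{n'}\bigr),
\]
with $\phi$ a unit modulo the denominator. This family is smooth over $D^2$, so point classes extend along local sections. Passing from the diagonal to a nearby fiber therefore gives an $A$-equivariant map
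\[
 \delta\colon P_{\nu+\nu',n+n'}\to P_{\nu,n}\wedge P_{\nu',n'}.
\]
The target is the contracted product, a torsor under $A/\langle q^n,q^{n'}\rangle$. The coproduct in $\bA$ of an element $u\in P_{\nu+\nu',n+n'}$ is the sum of its images under all these maps.

The same construction over $D^3$ shows that $\delta$ is coassociative, and clearly $\delta(1_{\nu+\nu'})=1_\nu\wedge1_{\nu'}$. Transport along the half-turn shows that
\begin{equation}\label{cocomm}
 \delta(u)=u'\wedge u''\quad\Longrightarrow\quad\delta(u)=\frac{b(\nu+n\ca,\nu'+n'\ca)}{b(\nu,\nu')}\;u''\wedge u' ,
\end{equation}
where the second $\delta$ has its factors in the opposite order.

\begin{lem}\label{normalize}
There are $u_{\nu,n}\in P_{\nu,n}$ with $u_{\nu,0}=1_\nu$ and
\[
 \delta(u_{\nu+\nu',n+n'})=b(\ca,\nu)^{n'}\,u_{\nu,n}\wedge u_{\nu',n'} .
\]
\end{lem}

\begin{proof}
We first choose $u_n\in P_{0,n}$ with $\delta(u_n)=u_a\wedge u_{n-a}$ for all $a$. For $a=0$ and $a=n$ this is automatic: the discrepancy is an element of $A/\langle q^n\rangle$ equal to its own square, by coassociativity.

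Proceed by induction on $n$, starting from any $u_1$. Let $0<a<n$ and $d=\gcd(a,n)$. The iterated map $P_{0,a}\wedge P_{0,n-a}\to P_{0,d}^{\wedge n/d}$ is a map of torsors under $A/\langle q^d\rangle$, hence bijective. By induction, the condition for $a$ is thus equivalent to
\[
 (*_d)\qquad u_n\mapsto u_d^{\wedge n/d}\quad\text{under the iterated }\delta .
\]
Condition $(*_d)$ determines $u_n$ modulo $q^d$, and it implies $(*_{d'})$ for $d'\mid d$. Start with an element satisfying $(*_1)$ and multiply it by $q^x$. The conditions $(*_d)$, for the proper divisors $d$ of $n$, become pairwise compatible congruences on the integer $x$. The Chinese remainder theorem solves them.

Now define $u_{\nu,n}$ by $\delta(u_{\nu,n})=u_n\wedge1_\nu$; this instance of $\delta$ is bijective. Coassociativity gives
\[
 \delta(u_{\nu,n+n'})=u_n\wedge u_{\nu,n'},\qquad\delta(u_{\nu+\nu',n})=u_{\nu,n}\wedge1_{\nu'},
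\]
and \eqref{cocomm} gives $\delta(u_{\nu,n'})=b(\ca,\nu)^{n'}1_\nu\wedge u_{n'}$. Hence both sides of the asserted formula have the image $b(\ca,\nu)^{n'}u_n\wedge1_\nu\wedge u_{n'}\wedge1_{\nu'}$ under the bijection $\delta\wedge\delta$.
\end{proof}

Let $E^{(n)}1_\nu\in\bA$ be the image of $u_{\nu,n}$. For general $G$, let $E_i^{(n)}$ be the image of the corresponding element of $\bA_{L_i}$. We have proved the following.

\begin{prop}\label{raising}
The elements $E_i^{(n)}\in\bA$ have degree $n\ca_i$, are killed by $q_i^n-1$, and act on fusion products by \eqref{coprod}.\qed
\end{prop}

\begin{lem}\label{rankone}
Let $G$ have semisimple rank one, and let $R$ be arbitrary. Let $\cF\in{}^pD^{\le0}$ be an equivariant complex on $\Gr_G$. If $\mu$ is antidominant, assume that $\cF$ vanishes on the orbit of $t^\mu$. Then
\[
 H^0\omega_\mu(\cF)=\sum_{n>0}E^{(n)}H^0\omega_{\mu-n\ca}(\cF).
\]
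\end{lem}

\begin{proof}
The quotient of the left side by the right side is a right exact functor of $\cF$. Filtering by orbits, we may assume that $\cF$ is the extension by zero of a perverse local system $\mathcal N$ on an orbit $O$ with lowest fixed point $t^\nu$, where $\nu\ne\mu$. Then $H^0\omega_\mu(\cF)$ is the top compactly supported cohomology of $\mathcal N$ on $S^+_\mu\cap O$.

This vanishes unless $\mu=\nu+n\ca$ with $0<n\le-\langle\alpha,\nu\rangle$. In that case $Z_{\nu,n}$ is a dense open subset of the irreducible variety $S^+_\mu\cap O$. Moreover $S^-_\nu\cap\bar O$ is an open cell in $O$, and $H^0\omega_\nu(\cF)$ consists of the sections of $\mathcal N$ on it. The operator $E^{(n)}$ evaluates a section at a point of $Z_{\nu,n}$ and maps the result to the coinvariants of $\mathcal N$. So it is surjective.
\end{proof}

\part{Twisted geometric Satake equivalence}

Until Theorem~\ref{absolute} we take $R=\Z[A]$.

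\section{Complex characters}\label{complex}

Let $\chi\colon A\to\C^\times$ be a character; in this section we suppress it from $b$, $Q$ and $q_i$. Let $\Lambda_\chi=\{\lambda:\chi(A_\lambda)=1\}$, and let $r_i$ be the order of $\chi(q_i)$. The \emph{twisted dual group} $H_\chi$ has weight lattice $\Lambda_\chi$. Its simple roots are the $\beta_i=r_i\ca_i$ for $r_i<\infty$, with coroots $\alpha_i/r_i$. On $\Lambda_\chi$ the form $Q$ is a homomorphism to $\{\pm1\}$, trivial on roots. Put $\epsilon(\lambda,\mu)=-1$ if $Q(\lambda)=Q(\mu)=-1$, and $\epsilon(\lambda,\mu)=1$ otherwise.

We use the characteristic zero theorem in the following form \cite[Theorem IV.7.15]{Re}. See \cite{GL,Zh} for the form of the sign, and \cite{Zh} for a detailed proof when the twist has finite order.
\begin{enumerate}
\item[(R3)] Constructible spherical sheaves with coefficients in $\C$, twisted through $\chi$, form a symmetric monoidal category equivalent to finite-dimensional representations of $H_\chi$, with the symmetry multiplied by $\epsilon$. Under this equivalence $\omega$ is the weight decomposition.
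\end{enumerate}
Writing $V_\chi(\lambda)$ for the irreducible representations, we get
\begin{equation}\label{ss}
 \bA^\pi_\chi=\prod_{\lambda\in\pi\cap\Lambda_\chi}\End V_\chi(\lambda).
\end{equation}

The tensor structure on $\omega$ in (R3) differs from ours by a $2$-cocycle $\sigma$ on $\Lambda_\chi$. That is, $x\otimes y\mapsto\sigma(\lambda,\mu)\,x\otimes y$ is an isomorphism from the ordinary tensor product to the fusion product. Comparing symmetries gives
\begin{equation}\label{sigma}
 \sigma(\mu,\lambda)/\sigma(\lambda,\mu)=\epsilon(\lambda,\mu)\,b(\lambda,\mu).
\end{equation}
A cocycle on a lattice is determined up to coboundary by its commutator. So we may take $\sigma$ to be any bilinear form satisfying \eqref{sigma}.

The next lemma is a version of the quantum Frobenius. Its last step is the uniqueness argument for simple graded spaces with operators used in \cite{Fi}.

\begin{lem}\label{frob}
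The action of the $E_i^{(n)}\in\bA_\chi$ on $V_\chi(\lambda)$ extends to a simple $\U_\chi$-module structure of highest weight $\lambda$, and this module lies in $\bZ_Q(\C)$.
\end{lem}

\begin{proof}
Let $\beta$ be in the root lattice of $H_\chi$. Call a natural operator $D$ of degree $\beta$ a \emph{$b$-derivation} if, on fusion products,
\[
 D(x\otimes y)=Dx\otimes y+b(\beta,\nu)\,x\otimes Dy\qquad(x\text{ of weight }\nu).
\]
By \eqref{sigma}, the $b$-derivations are exactly the operators $\tilde\xi\colon x\mapsto\sigma(\beta,\nu)^{-1}\xi x$, where $\xi\in\operatorname{Lie}H_\chi$ has weight $\beta$.

By Proposition~\ref{raising}, $E_i^{(n)}=0$ unless $r_i\mid n$. If $r_i=\infty$, put $F_i^{(n)}=0$ for $n>0$; in this case $\alpha_i$ vanishes on $\Lambda_\chi$. Otherwise $e_i=E_i^{(r_i)}$ is a $b$-derivation. By induction on $s\ge2$, the difference $E_i^{(r_is)}-e_i^s/s!$ is a $b$-derivation of degree $s\beta_i$, hence zero. Lemma~\ref{rankone}, applied to $\Res_i$ of the adjoint representation with $\mu=\beta_i$, shows that $e_i\ne0$.

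Let $f_i$ be the $b$-derivation of degree $-\beta_i$ for which $[e_i,f_i]$ acts on weight $\nu$ by $\langle\alpha_i,\nu\rangle/r_i$. For $i\neq j$, \eqref{sigma} gives $b(\beta_i,\beta_j)e_if_j=f_je_i$. Define
\[
 F_i^{(r_is)}=(-1)^{(r_i-1)s}f_i^s/s!,\qquad F_i^{(n)}=0\quad\text{if }r_i\nmid n .
\]

These operators satisfy (Q1). This is clear for $i\neq j$, and for $r_i=\infty$. In the remaining case let $q=q_i$ and $r=r_i$. When $r\mid N$, the binomial $\binom Nt_q$ vanishes for $r\nmid t$ and equals $\binom{N/r}{t/r}$ for $r\mid t$. Also $q^{\binom{rs}2}=(-1)^{(r-1)s}$. So both sides of (Q1) vanish unless $r$ divides $a$ and $c$, and then it is the usual identity for divided powers in $\mathfrak{sl}_2$.

Let $L$ be the simple $\U_\chi$-module of highest weight $\lambda$. Both $L$ and $V_\chi(\lambda)$ are simple for the operators $1_\nu$, $E_i^{(n)}$ and $F_i^{(n)}$. In their direct sum, take the subspace generated under the $F_i^{(n)}$ by the sum of the two highest weight vectors. By (Q1) it is stable under all the operators, and its $\lambda$-weight space is a line. So it is the graph of an isomorphism $L\cong V_\chi(\lambda)$. The relations of Definition~\ref{center} hold by construction.
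\end{proof}

\begin{cor}\label{plus}
The elements $E_i^{(n)}1_\nu$ define a homomorphism $\U^+\to\bA^\pi$.
\end{cor}

\begin{proof}
Every relation of $\U^+$ holds in every $\bA^\pi_\chi$, by \eqref{ss} and Lemma~\ref{frob}. It holds in $\bA^\pi$ by Proposition~\ref{monad} and Lemma~\ref{detect}.
\end{proof}

\section{Absolute twisted Satake: lowering operators}

Let $\lambda$ be dominant. Let $\mathcal J$ be the extension by zero of the perverse local system on $\Gr^\lambda$ with stalk $\Z[A/A_\lambda]$, and put $M(\lambda)=H^0\omega(\mathcal J)$. If $\lambda$ is maximal in $\pi$, then $\pH\mathcal J$ represents $\omega_{w_0\lambda}$ on sheaves with weights in $W\pi$. Hence
\[
 M(\lambda)=\bA^\pi1_{w_0\lambda}.
\]
This is a permutation module. Its lowest weight space is generated by $x=1_{w_0\lambda}$.

\begin{lem}\label{standard}
We have $M(\lambda)=\U^+x$. The action of $\U^+$ extends to $\U$ and makes $M(\lambda)$ a quotient of $\Delta(\lambda)$.
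\end{lem}

\begin{proof}
We adapt an argument from \cite{BG}. Let $\mu\ne w_0\lambda$. The space $M(\lambda)_\mu$ is a direct sum of cyclic modules, indexed by the components $C$ of $S^+_\mu\cap\Gr^\lambda$.

Define an open set $O_i\subset\Gr_{L_i}$ as follows. If $\langle\alpha_i,\mu\rangle\le0$, it is the complement of the closure of the orbit of $t^\mu$; otherwise it is everything. Let $\mathcal J_i$ be the extension by zero of $(\Res_i\mathcal J)|_{O_i}$, and let $l_i\colon S^+_\mu\to\Gr_{L_i}$ be the projection. By base change, $H^0\omega_\mu(\mathcal J_i)$ is the sum of the summands indexed by those $C$ which meet $l_i^{-1}(O_i)$. By Lemma~\ref{rankone}, these summands lie in $\sum_{n>0}E_i^{(n)}M(\lambda)_{\mu-n\ca_i}$.

Every $C$ meets some $l_i^{-1}(O_i)$. This assertion does not involve the gerbe, so we check it at the trivial character. There the components give a basis of $V_1(\lambda)_\mu$, and this weight space is $\sum_ie_iV_1(\lambda)_{\mu-\ca_i}$. The semi-infinite orbit of $t^{\mu-\ca_i}$ in $\Gr_{L_i}$ lies in $O_i$, so $V_1(\lambda)_{\mu-\ca_i}=H^0\omega_{\mu-\ca_i}(\mathcal J_i)$. Hence the spaces $H^0\omega_\mu(\mathcal J_i)$ span $V_1(\lambda)_\mu$, which proves the assertion. Induction on $\mu$ gives $M(\lambda)=\U^+x$.

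Now embed $M(\lambda)$ in $\prod_\chi M(\lambda)_\chi$. Each factor is $V_\chi(\lambda)$ or zero, so the product is a $\U$-module by Lemma~\ref{frob}. In it $x$ is a lowest weight vector. Therefore $\U x=\U^+x=M(\lambda)$, and (Q2) finishes the proof.
\end{proof}

\begin{prop}\label{phi}
The map of Corollary~\ref{plus} extends uniquely to $\U$ and induces a homomorphism $\phi\colon\bar\bS^\pi\to\bA^\pi$. These homomorphisms are compatible with changing $\pi$ and with tensor products, and each $\phi_\chi$ is surjective.
\end{prop}

\begin{proof}
Let $\lambda$ be maximal in $\pi$ and put $e=1_{w_0\lambda}$. The modules killed by $e$ are the sheaves vanishing on $\Gr^\lambda$, so $\bA^\pi/\bA^\pi e\bA^\pi=\bA^{\pi\setminus\lambda}$. Consider the multiplication map
\[
 M(\lambda)\otimes_Re\bA^\pi\to\bA^\pi e\bA^\pi .
\]
Its source is a permutation module. Its composite with the inclusion into $\bA^\pi$ is injective at every $\chi$, by \eqref{ss}. So the map is bijective.

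By induction and Lemma~\ref{standard}, the left $\U^+$-module $\bA^\pi$ is an iterated extension of $\U$-modules. By Proposition~\ref{borel} it is a $\U$-module, in a unique way. Right multiplications are $\U^+$-linear, hence $\U$-linear. So $\U$ acts through left multiplications, which defines $\U\to\bA^\pi$.

Compatibility with $\pi$ follows from the uniqueness in Proposition~\ref{borel}. So does compatibility with tensor products, in view of Proposition~\ref{raising}. For the same reason, the induced action on $V_\chi(\lambda)$ is that of Lemma~\ref{frob}. The relations defining $\bar\bS^\pi$ therefore hold at every $\chi$, and so they hold in $\bA^\pi$. Finally, the $V_\chi(\lambda)$ are pairwise non-isomorphic simple $\U_\chi$-modules, so $\phi_\chi$ is onto by \eqref{ss}.
\end{proof}

\section{Absolute twisted Satake: the isomorphism}

\begin{prop}\label{inj}
The map $\phi$ is injective, and $\bar\bS^\pi$ is a permutation module.
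\end{prop}

\begin{proof}
By (Q3) and (Q4), $\bar\bS^\pi$ is spanned by the elements $m_\gamma1_\lambda m'_{\gamma'}$ with $\lambda\in\pi$ and $\gamma,\gamma'\in\mathcal B(\lambda)$. Such an element is fixed by the subgroup $A_{\lambda,\gamma,\gamma'}$ generated by $A_\lambda$ and the $q_i^a$, where $F_i^{(a)}$ or $E_i^{(a)}$ runs over its factors. We get a surjection
\[
 P=\bigoplus_{\lambda,\gamma,\gamma'}\Z[A/A_{\lambda,\gamma,\gamma'}]\to\bar\bS^\pi .
\]

Let $\chi$ be torsion. A summand survives in $P_\chi$ exactly when $\lambda\in\Lambda_\chi$ and, in the string expressions of $\gamma$ and $\gamma'$, each exponent of $\tilde f_i$ is divisible by $r_i$.

Kashiwara's similarity theorem \cite[Theorem 5.1]{Ka} embeds the crystal of $V_\chi(\lambda)$ in $\mathcal B(\lambda)$. The embedding preserves the highest element and carries the $i$-th lowering operator to $\tilde f_i^{r_i}$. (In the path model, the root operator for $r\ca$ is the $r$-th power of the one for $\ca$.) Every $\gamma$ satisfying the divisibility condition lies in its image. Consequently
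\[
 \dim P_\chi\le\sum_{\lambda\in\pi\cap\Lambda_\chi}(\dim V_\chi(\lambda))^2=\dim\bA^\pi_\chi .
\]
The map $P_\chi\to\bA^\pi_\chi$ is surjective, so it is bijective. By Lemma~\ref{detect}, $P\to\bA^\pi$ is injective. Both claims follow.
\end{proof}

\begin{prop}\label{surj}
The map $\phi$ is surjective.
\end{prop}

\begin{proof}
Let $a\in\bA^\pi1_\nu$. For large $N$, let $\lambda$ be $N$ times the sum of the positive coroots. Then $w_0\lambda=-\lambda$, the coweight $\lambda+\nu$ is dominant, and $A_\lambda$ lies in the subgroup generated by the $q_i^N$.

Let $M=M(\lambda)\otimes M(\lambda+\nu)$. Let $x\in M_\nu$ be the tensor product of the lowest weight generator of the first factor with the highest weight generator of the second. By Lemma~\ref{standard} and \cite[\S23.3]{Lu}, $M=\U x$. Lift $a$ to $\bA^{\pi'}1_\nu$, with $\pi'\supset\pi$ large enough that $M$ is an $\bA^{\pi'}$-module. There is then $u\in\U1_\nu$ with $ax=\phi(u)x$.

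Let $\chi$ be a character with $\chi(q_i^N)=1$ for all $i$. We claim that $a-\phi(u)$ vanishes in $\bA^\pi_\chi$. This is trivial unless $\nu\in\Lambda_\chi$, and in that case $M_\chi\cong V_\chi(\lambda)\otimes V_\chi(\lambda+\nu)$. As a representation of $H_\chi$, this tensor product is generated by the vector $x$ of weight $\nu$, with defining relations \cite[\S23.3]{Lu}
\[
 e_i^sx=0\quad(sr_i>2N),\qquad f_i^sx=0\quad(sr_i>2N+\langle\alpha_i,\nu\rangle).
\]
Once $N$ is large in terms of $\pi$, independently of $\chi$, these relations hold for every vector $y$ of weight $\nu$ in an $\bA^\pi_\chi$-module, for reasons of weight. So $y$ is the image of $x$ under a homomorphism, and $a-\phi(u)$ kills $y$. This proves the claim.

The quotient of $\bA^\pi$ by all the $q_i^N-1$ is a permutation module. By the claim and Lemma~\ref{detect}, $a-\phi(u)$ vanishes in it. Thus the cokernel $C$ of $\phi$ satisfies
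\[
 C=\sum_i(q_i^N-1)C\qquad\text{for all large }N .
\]
The module $C$ is finitely presented. So it is induced from a finitely generated module $C_0$ over $\Z[A_0]$, where $A_0$ is a finitely generated subgroup containing the $q_i$. By faithful flatness $C_0$ satisfies the same equations. Every maximal ideal of $\Z[A_0]$ has finite residue field, so it contains all the $q_i^N-1$ for suitable arbitrarily large $N$. Nakayama's lemma gives $C_0=0$.
\end{proof}

The algebras $\bar\bS^\pi$ and $\bA^\pi$, and their coproducts, commute with base change along $\Z[A]\to R$. Both symmetries are given by \eqref{diag}. With Proposition~\ref{monad}, this proves the theorem at one point.

\begin{thm}\label{absolute}
For every commutative ring $R$ and every sf $A$-gerbe with $A\to R^\times$, the fiber functor induces an equivalence of symmetric monoidal categories
\[
 \Sph(\sG)\cong\bZ_Q(R).\qed
\]
\end{thm}

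\section{Relative twisted Satake}

Theorem~\ref{absolute} identifies the stack $\sZ$ of Section~\ref{fusion} with $\bZ_Q(R)$ over each disc. The identification depends on the trivializations $\tau_\lambda$, their tensor structure, and the elements $u_n$ of Lemma~\ref{normalize}. Two sets of choices differ locally by a \emph{rescaling}. This is a symmetric autoequivalence that is the identity on graded modules, multiplies each $E_i^{(n)}1_\lambda$ by a unit, and has tensor structure given by a unit on each $M_\lambda\otimes N_\mu$. Its effect on the $F_i^{(n)}$ is determined by Proposition~\ref{borel}.

So $\sZ$ is glued from copies of $\bZ_Q(R)$ by rescalings. In it the weight space $M_\lambda$ is twisted by the restriction of $\sG_1$ to the section $t^\lambda$, and the raising operators are labelled by the torsors $P_{\nu,n}$.

For a box $V$ with $m$ discs, let $\Rep(V,\sZ)$ be the category of perverse sheaves on $V$ with $m$ commuting actions of some $\bar\bS^\pi$, one attached to each disc. For $V'\subset V$ there is a functor
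\[
 \otimes\colon\Rep(V',\sZ)\to\Rep(V,\sZ)|_{V'} .
\]
It combines, by the tensor product of $\sZ$, the actions attached to discs of $V'$ lying in the same disc of $V$. It does not change the underlying perverse sheaf, and by symmetry it does not depend on an ordering of the discs.

\begin{defn}
A \emph{factorizable representation} is a family of objects $\cM_V\in\Rep(V,\sZ)$, indexed by the boxes in $X^n$ and having finitely many weights altogether, with transitive isomorphisms $\otimes(\cM_{V'})\cong\cM_V|_{V'}$. These form the category $\FRep_n(\sZ)$. The \emph{outer product} of two such families is $\pH$ of their external tensor product, where a disc occurring in both factors acts through the tensor product of $\sZ$.
\end{defn}

When $\sZ$ is the constant stack of representations of a group, this is the category of \cite{Ga1} and \cite{Re}.

\begin{thm}\label{main}
Let $G$ be a connected complex reductive group, $X$ a smooth complex curve, $R$ any commutative ring, and $\sG_n$ any sf $R^\times$-gerbe. For every $n$ the fiber functor induces an equivalence
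\[
 \Sph(\sG_n)\cong\FRep_n(\sZ),
\]
where $\sZ$ is the above form of the M\"uger center $\bZ_Q(R)$. These equivalences carry outer convolution to the outer product.
\end{thm}

\begin{proof}
By Proposition~\ref{monad}, a spherical sheaf over a box $V$ is a perverse sheaf $\cM$ on $V$ with an action of some $\cA^Y$. Boxes form a basis. So such an action amounts to actions of the $\bA(V')$ on the $\cM|_{V'}$, for all boxes $V'\subset V$, compatible with restriction. They factor through a single $\cA^Y$ exactly when finitely many weights occur altogether. By Section~\ref{fusion} and Theorem~\ref{absolute}, this is a factorizable representation over $V$. These equivalences are compatible with shrinking $V$, and spherical sheaves glue. This proves the first claim.

For convolution, let $\cF_1\in\Sph(\sG_n)$ and $\cF_2\in\Sph(\sG_m)$. Where the two groups of points are disjoint, the required isomorphism is factorization. We extend it by moving the second group.

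Let $V'$ be a relatively compact box in a box $V\subset X^{n+m}$. Let $\Xi$ be a polydisc of small translations, with one coordinate for each disc of $V$. Map $V'\times\Xi$ to $V$ by translating the second group of points. Since $\Xi$ is contractible, $\cF_2$ and its gerbe extend to a family that is constant along $\Xi$. Let $\mathcal C$ be the derived convolution over $V'\times\Xi$; we omit the shift by $\dim\Xi$.

In the convolution diagram, the preimage of $S^+_\nu$ is stratified by the twisted products of $S^+_{\nu_1}$ and $S^+_{\nu_2}$ with $\nu_1+\nu_2=\nu$. They are topologically ordinary products, because $S^+_{\nu_1}$ is contractible. So $\omega_\nu(\mathcal C)$ is an iterated extension of the pullbacks from $V'$ of the complexes $\omega_{\nu_1}\cF_1\boxtimes^L\omega_{\nu_2}\cF_2$. Hence $\omega(\pH\mathcal C)$ is pulled back from $V'$.

Let $O\subset V'\times\Xi$ be the open set where the two groups are disjoint. The map $O\to V'$ is smooth and surjective with connected fibers, so pullback along it is fully faithful on perverse sheaves. The factorization isomorphism over $O$ therefore descends to $V'$, together with its compatibility with the actions. Restricting to $V'\times\{0\}$ gives the required isomorphism.

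Any two such deformations are restrictions of their composite, to which the same argument applies. So the isomorphism is independent of the choices, and the local isomorphisms glue. Associativity follows in the same way by moving two groups of points.
\end{proof}

Taking $n=m=1$ and restricting to the diagonal shows that the fusion product in Theorem~\ref{absolute} is convolution. If $R$ is noetherian, Proposition~\ref{monad} holds with the same proof for constructible sheaves. Both theorems then match sheaves with finitely generated stalks with finitely generated objects.

\part{Connections}

\section{Relation to the result of Reich}

Take $A=R^\times$ with $R\neq0$, and let $A_0\subset A$ be generated by the values of $Q$. Let $\check G_Q$ be the split reductive group scheme with weight lattice $\ker\kappa$, simple roots $r_i\ca_i$ and simple coroots $\alpha_i/r_i$, where $r_i$ is the order of $q_i$ when this is finite.

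\begin{cor}\label{fields}
Suppose that $a-1$ is invertible for every $a\in A_0\setminus\{1\}$. This holds, for example, when $R$ is a field of any characteristic. Then $\Sph(\sG)$ is equivalent, as a symmetric monoidal category, to the category of representations of $\check G_Q$ over $R$ with finitely many weights, with the symmetry multiplied by $\epsilon$.
\end{cor}

\begin{proof}
Choose $b$ with values in $A_0$, and put $R_0=\Z[A_0][(a-1)^{-1}:a\ne1]$. This ring maps to $R$. The group $A_0$ embeds in the multiplicative group of a residue field of $R$, so its torsion subgroup is cyclic. Hence $R_0$ is a localization of a Laurent polynomial ring over some $\Z[\zeta]$. Choose an embedding $R_0\subset\C$ and extend the resulting character of $A_0$ to a character $\chi$ of $A$. Then $H_\chi=\check G_{Q,\C}$.

The isomorphism $P\cong\bar\bS^\pi$ of Proposition~\ref{inj} is defined over $\Z[A_0]$, and each of its summands becomes $R_0$ or zero over $R_0$. So $\bar\bS^\pi_{R_0}$ is free. It is therefore the $R_0$-subalgebra of \eqref{ss} generated by the $1_\nu$, $e_i^s/s!$ and $f_i^s/s!$.

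Choose $\sigma$ in \eqref{sigma} with values in $\pm A_0$. Up to units of $R_0$ on each weight space, these generators are then the divided powers of Chevalley generators of $H_\chi$. So $\bar\bS^\pi_{R_0}$ is the generalized Schur algebra of $\check G_Q$ \cite{Don}. Its modules, after any base change, are the representations with weights in $W\pi$. The form $\sigma$ identifies the tensor products and the symmetries. Base change to $R$ and apply Theorem~\ref{absolute}.
\end{proof}

If $R=k$ is an algebraically closed field, a rescaling is isomorphic to an automorphism of $\check G_Q$ that is trivial on the maximal torus. Such an automorphism is inner. Then $\sZ$ is the twist of the category in Corollary~\ref{fields} by a $Z(\check G_Q)(k)$-gerbe on $X$. Theorem~\ref{main} thus takes the form of Reich's theorem, now in every characteristic.

\section{Failure of the description by a dual group}

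The hypothesis of Corollary~\ref{fields} cannot be dropped, even by changing the group.

\begin{cor}\label{nogroup}
Let $G=\mathrm{SL}_2$ and $R=\Z$. Let $\sG$ be the gerbe of square roots of the determinant bundle of the standard representation, so that $Q(\ca)=-1$. The abelian category of constructible objects of $\Sph(\sG)$ is not equivalent to the category of finitely generated representations of any flat affine group scheme over $\Z$.
\end{cor}

\begin{proof}
Here $\kappa$ is trivial, and $\bZ_Q(\Z)$ consists of the modules at $q=-1$ on which $2E=2F=0$. The Weyl module $\Delta(\ca)$ has basis $x,Fx,F^{(2)}x$. Since $(2)_q=0$, the line $\Z Fx$ is a submodule. The quotient $M=\Delta(\ca)/2\Z Fx$ lies in $\bZ_Q(\Z)$ and has weight spaces $\Z$, $\Z/2$, $\Z$, and $F\ne0$ on it.

On a torsion-free object of $\bZ_Q(\Z)$ we have $F=0$. So $M$ is not a quotient of a torsion-free object. For a flat affine group scheme over $\Z$, on the other hand, every finitely generated representation is a quotient of a torsion-free one \cite{Se}.
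\end{proof}

In this example the torsion-free objects are representations of the metaplectic dual group $\mathrm{SL}_2$. The objects killed by $2$ are the representations of the Langlands dual group $\mathrm{PGL}_2$ over $\mathbb F_2$. The quantum group describes both, together with the extensions between them.

\end{document}
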